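\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{complem}[thm]{Complement}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\disc}{\operatorname{Disc}}
\newcommand{\jac}{\operatorname{Jac}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Igusa zeta functions]{Rationality of Igusa zeta functions\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Igusa zeta function of a polynomial in $n$ variables over a local field of characteristic $p>(n+2)!$ is rational. There is no restriction on the degree, the coefficients or the singularities of the polynomial.
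\end{abstract}

\maketitle

Let $K=\F_q((t))$ be a local field of characteristic $p$, and $O=\F_q[[t]]$. For $f\in O[x_1,\dots,x_n]$, let $N_m$ be the number of zeros of $f$ in $(O/t^m)^n$. The {\it Poincar\'e series} and the {\it Igusa zeta function} of $f$ are
$$
P_f(T):=\sum_{m\geq 0}N_mT^m\qtq{and} Z_f(s):=\int_{O^n}|f|^s\,|dx|.
$$
They determine each other, since $(1-T)P_f(q^{-n}T)=1-TZ_f(s)$ for $T=q^{-s}$.
Borevich and Shafarevich conjectured that the corresponding series over the $p$-adic numbers is rational, and Igusa proved this \cite{Igu74}. In positive characteristic rationality is a long-standing problem; see \cite{Den91} for a survey of the subject. We settle it when $p$ is large compared with the number of variables.

\begin{thm}\label{main.thm}
Assume that $p>(n+2)!$. Then, for every $f\in O[x_1,\dots,x_n]$, the series $P_f(T)$ is a rational function of $T$, and $Z_f(s)$ is a rational function of $q^{-s}$.
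\end{thm}

\begin{complem}\label{main.compl}
Assume that $p>(n+2)!$. Let $X$ be a smooth, quasi-projective $K$-variety of dimension $n$, and $\Omega\subset X(K)$ a compact, open subset. Let $f_1,\dots,f_r$ be nonzero regular functions, $\omega$ a nonzero regular $n$-form, and $\chi_j$ continuous characters of $K^\times$ with $\chi_j(t)=1$. Then
$$
\int_\Omega\ \prod_j\chi_j(f_j)|f_j|^{s_j}\ |\omega|\qquad(\operatorname{Re}s_j\geq 0)
$$
is a Laurent polynomial in the $q^{-s_j}$, divided by a product of terms $1-q^{-b-\sum a_js_j}$ with integers $a_j\geq 0$ and $b\geq 1$.
\end{complem}

Igusa's proof uses embedded resolution, and the later proof of Denef \cite{Den84} uses quantifier elimination and cell decomposition. Neither is available over $\F_q((t))$. Rationality was known for $n\leq 3$, where \cite{CJS20} provides the resolution, and for special polynomials, such as the Newton nondegenerate ones \cite{Zun03}. It also holds by transfer from characteristic 0 when $p$ is large compared with both $n$ and $\deg f$ \cite{CL10}. For a given $K$, transfer reaches only bounded degrees. The primes $p\leq (n+2)!$ are not covered here, and for these the problem stays open when $n\geq 4$.

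The closest earlier work is that of Perry and Schreieder \cite{PS26}. They resolve singularities when $p$ exceeds a bound depending only on the dimension, by applying Jung's method to a projection with bounded local degrees. We follow this strategy, but do not use their theorem. The field $K$ is imperfect, so a log resolution with smooth strata need not exist, and a resolution over $\bar K$ does not compute $Z_f$. Instead we simplify the singularities only at the $K$-points.

Lowering multiplicities by projecting from points is due to Albanese \cite{Alb24}, and Abhyankar combined it with tame ramification for threefolds \cite{Abh66}. Section~\ref{sec.2} adapts the argument of \cite[Sec.4]{BM88}. For monomial parametrizations over $p$-adic fields see \cite{DvdD88}.

Inseparability appears already in 2 variables, no matter how large $p$ is. In the next example, projecting from the singular point moves it away from the $K$-points.

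\begin{exmp}
The curve $f:=y^p-tx^p-x^{p+1}=0$ has multiplicity $p$ at the origin. Over $K(t^{1/p})$ it is the cusp $y_1^p=x^{p+1}$, whose log resolution takes $p+1$ blow-ups.

Blow up the origin once. In the chart $y=xu$ we get $f=x^p(u^p-t-x)$. The two components meet only where $x=u^p-t=0$, and this is not a $K$-point. The other chart contains no further intersection. Thus $f$ is a monomial in suitable coordinates at every $K$-point of the blow-up, and $(1-q^{-1-s})(1-q^{-2-ps})$ is a denominator for $Z_f$.
\end{exmp}

\begin{notation}
Varieties are over $K$, integral and generically smooth. A {\it model} of a field $F$ is a projective variety with function field $F$. We give $X(K)$ the $t$-adic topology, so proper morphisms induce proper maps. The set $X^{\rm sm}(K)$ of smooth points is an analytic manifold, and it meets every proper closed subset of $X$ in a null set.

A function on an open subset of $K^n$ is {\it Nash} if, near each point $a$, it is given by an element of the henselization $R_a$ of the local ring of $\A^n$ at $a$. Nash functions are analytic. They are closed under composition and differentiation, and satisfy the inverse function theorem. The ring $R_a$ is regular, hence factorial, and Weierstrass preparation holds in it \cite{Laf65}. A map to $X(K)$ is Nash if its coordinates in affine charts are.

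A quotient of Nash functions is {\it monomial at $a$} if it equals $\epsilon\prod_i(y_i-a_i)^{m_i}$, where $\epsilon\in R_a^\times$ and $m_i\in\Z$. This is an open condition on $a$. We say {\it monomial} if it holds at every point. An $n$-form is monomial if its coefficient is. If a product of Nash functions is monomial, then so is each factor.
\end{notation}

\begin{defn}\label{param.defn}
Let $X$ be a variety of dimension $n$, and $\Omega\subset X(K)$ compact and open. A {\it parametrization} of $\Omega$ is a Nash map $\phi:\Omega'\to\Omega$, where $\Omega'\subset K^n$ is compact and open, such that
\begin{enumerate}
\item $\phi$ is a local isomorphism to $X^{\rm sm}(K)$ at almost every point of $\Omega'$, and
\item almost every point of $\Omega\cap X^{\rm sm}(K)$ has exactly one preimage.
\end{enumerate}
Images and preimages of null sets under $\phi$ are null. Therefore parametrizations can be composed, and the change of variables formula holds for them. They can be restricted to compact, open subsets of $\Omega$. We can also take finite disjoint unions, after translating the domains apart.
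\end{defn}

We derive (\ref{main.thm}) and (\ref{main.compl}) from the following substitute for resolution.

\begin{thm}\label{param.thm}
Assume that $p>(n+2)!$. Let $X$ be a projective variety of dimension $n$, $f_1,\dots,f_r$ nonzero rational functions, and $\omega$ a nonzero rational $n$-form. Then $X(K)$ has a parametrization $\phi$ such that the $\phi^*f_j$ and $\phi^*\omega$ are monomial.
\end{thm}

\begin{say}[Plan of the proof]\label{plan}
We use induction on $n$, the case $n=0$ being trivial. There are 4 steps.

\medskip
\ref{plan}.1 (Changing the model)
We find one normal model $Z$ of $K(X)$ with the following property. For every $z\in Z(K)$ there is a finite morphism $\pi:Z\to\PP^n$ of local degree $<p$ at $z$. The branch locus, and the images of the divisors of the $f_j$ and of $\omega$, lie on a hypersurface $\Delta$ of multiplicity $<p$ at $\pi(z)$.

To get $Z$, we take an embedding of high degree, and keep projecting from $K$-points where this fails. Each projection lowers the embedding dimension by 1, and the degree of $\Delta$ by more than $(n+2)!$, so the process stops; see Section~\ref{sec.1}.

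\medskip
\ref{plan}.2 (Simplifying the branch locus)
Since $\Delta$ has multiplicity $<p$, the Tschirnhaus transformation is available. Together with (\ref{param.thm}) in dimension $n-1$, it gives a parametrization of a neighborhood of $\pi(z)$ that makes the equation of $\Delta$ monomial; see Section~\ref{sec.2}.

\medskip
\ref{plan}.3 (Local charts)
The pull-back of the cover is tame, hence toric by Abhyankar's lemma. A toric resolution then parametrizes a neighborhood of $z$ in $Z(K)$; see Section~\ref{sec.3}.

\medskip
\ref{plan}.4 (Assembling)
The charts made for different points need not be compatible. However, they all live on the totally disconnected space $Z(K)$, so we can make them disjoint. One more toric subdivision takes us back to $X$; see Section~\ref{sec.4}.
\end{say}

\begin{say}[Other series]
Let $p>(n+2)!$, and let $\Omega\subset O^n$ be defined by a Boolean combination of conditions $|g_i|\leq|h_i|$, where the $g_i,h_i$ are polynomials. Then $\int_\Omega|f|^s|g|\,|dx|$ is rational in $q^{-s}$ for all polynomials $f,g$. Indeed, on each of the balls used in (\ref{integral.say}), the conditions become linear inequalities between the valuations of the coordinates. We are left with generating series of lattice points in rational polyhedra.

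Splitting $O^n$ according to which $|f_j|$ is the largest, we see that (\ref{main.thm}) also holds for the Poincar\'e series of a system $f_1=\cdots=f_r=0$, with the same bound for all $r$.
\end{say}

\section{Projections with small ramification}\label{sec.1}

In this section we fix the function field $F$ of a variety of dimension $n\geq 1$, elements $f_j\in F^\times$, and a nonzero rational $n$-form $\omega$. We use only that $K$ is infinite.

\begin{say}[Good projections]\label{good.say}
A prime divisor on a normal model of $F$ is {\it special} if, at its generic point, the model is not smooth, or some $f_j$ is not a unit, or $\omega$ does not generate the sheaf of $n$-forms. This depends only on the valuation defined by the divisor. Each normal model has finitely many special divisors.

Call a finite dimensional $K$-subspace $V\subset F$ {\it birational} if the ratios of its elements generate $F$. It defines a model
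$$
X_V\subset\PP(V):=\operatorname{Proj}\operatorname{Sym}V.
$$
The $K$-points of $\PP(V)$ correspond to the hyperplanes of $V$. Let $Z_V$ be the normalization of $X_V$, and $D_V$ the sum of the special divisors of $Z_V$.

A subspace $U\subset V$ of dimension $n+1$ is {\it good} if it has no base points on $X_V$, and the resulting finite morphism $\pi_U:Z_V\to\PP(U)\cong\PP^n$ is separable. A general $U$ is good, since $X_V$ is generically smooth. For a good $U$ set
$$
\Delta_U:=\disc(\pi_U)+(\pi_U)_*D_V.
$$
Here $\disc(\pi_U)$ is the discriminant divisor, computed at the codimension 1 points of $\PP(U)$, over which $\pi_U$ is flat. By purity of the branch locus \cite[X.3.1]{SGA1} and normality, the following holds.
\begin{enumerate}
\item Over $\PP(U)\setminus\Delta_U$ the morphism $\pi_U$ is \'etale, the $f_j$ are units, and $\omega$ generates the sheaf of $n$-forms.
\end{enumerate}

The {\it local degree} $e_z(\pi_U)$ is the rank of the henselization of $\OO_{Z_V,z}$ over the henselization of $\OO_{\PP(U),\pi_U(z)}$. The local degrees in a fiber add up to $\deg\pi_U$.
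\end{say}

\begin{prop}\label{small.prop}
Assume that $p>(n+2)!$. There is a birational $V\subset F$ such that, for every $z\in Z_V(K)$, some good $U\subset V$ satisfies
$$
e_z(\pi_U)+\mult_{\pi_U(z)}\Delta_U\leq(n+2)!.
\eqno{(\ref{small.prop}.1)}
$$
\end{prop}

Proof. Since $F/K$ is separable, $F$ is the function field of a hypersurface in $\PP^{n+1}$. Let $Y$ be its normalization and $L$ the pull-back of a hyperplane. Then $L$ is ample, and there is a birational subspace $\Lambda\subset H^0(Y,L)\subset F$ of dimension $\leq n+2$.

For $m\gg1$ set $V_0:=H^0(Y,mL)$, so $Z_{V_0}=Y$. Let $N$ be the largest integer such that $(n+2)N<h^0\bigl(Y,(m-1)L\bigr)$. Thus
$$
N=\frac{(L^n)}{(n+2)\cdot n!}\,m^n+O(m^{n-1}).
\eqno{(\ref{small.prop}.2)}
$$
Every subspace $V\subset V_0$ of codimension $\leq N$ is birational. Indeed, the multiplication map
$$
H^0\bigl(Y,(m-1)L\bigr)\to\operatorname{Hom}(\Lambda,V_0/V)
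$$
has a nonzero kernel, so $V$ contains $s\Lambda$ for some $s\neq0$.

If $U\subset V_0$ is good, then $\disc(\pi_U)$ is the push-forward of the different. By duality, the different is linearly equivalent to $K_Y+(n+1)mL$, where $K_Y$ is the Weil divisor class of the dualizing sheaf. Therefore
$$
\begin{array}{rcl}
\deg\Delta_U&=&\bigl(K_Y+D_{V_0}+(n+1)mL\bigr)\cdot(mL)^{n-1}\\[1ex]
&=&(n+1)(L^n)\,m^n+O(m^{n-1}).
\end{array}
\eqno{(\ref{small.prop}.3)}
$$
Note that $D_{V_0}$ does not depend on $m$. Set $c:=(n+2)!$. The quotient of (\ref{small.prop}.3) by (\ref{small.prop}.2) tends to $c$, so we can fix $m$ such that $\deg\Delta_U<(c+1)N$ for every good $U\subset V_0$.

Suppose that the proposition is false. For $0\leq i<N$, given $V_i$, pick $z_i\in Z_{V_i}(K)$ for which no good $U\subset V_i$ satisfies (\ref{small.prop}.1). Let $V_{i+1}\subset V_i$ be the hyperplane corresponding to the image of $z_i$ in $\PP(V_i)$. All of $V_0,\dots,V_N$ are birational.

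Choose any good $U_N\subset V_N$. Working backwards, (\ref{drop.lem}) gives good subspaces $U_i\subset V_i$. Set $d_i:=\deg\Delta_{U_i}-\deg\Delta_{U_{i+1}}$. If $d_i\leq c$, then the number $e$ in (\ref{drop.lem}) is $\leq c<p$ by (\ref{drop.lem}.1). Then (\ref{drop.lem}.2) shows that $U_i$ satisfies (\ref{small.prop}.1) at $z_i$, contrary to our choice.

Thus $d_i\geq c+1$ for every $i$. Summing gives $\deg\Delta_{U_0}\geq(c+1)N$, a contradiction. \qed

\begin{lem}\label{drop.lem}
Let $V$ be birational, $\xi\in X_V(K)$, and $V'\subset V$ the corresponding hyperplane. Assume that $V'$ is birational, and let $U'\subset V'$ be good. Then there is a good $U\subset V$ with the following properties. Let $o\in\PP(U)$ be the image of $\xi$, and $e$ the sum of the local degrees of $\pi_U$ at the points of $Z_V$ over $\xi$. Then
\begin{enumerate}
\item $\deg\Delta_U-\deg\Delta_{U'}\geq e$, and
\item $\deg\Delta_U-\deg\Delta_{U'}\geq e+\mult_o\Delta_U$ if $e<p$.
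\end{enumerate}
\end{lem}

Proof. The projection $X_V\setminus\{\xi\}\to X_{V'}$ is birational, hence an isomorphism over a dense, smooth, open $G\subset X_{V'}$. We view $G$ as an open subset of both $Z_V$ and $Z_{V'}$.

Choose a $K$-point $o'\in\PP(U')\setminus\Delta_{U'}$ whose fiber $T\subset X_{V'}$ lies in $G$. Then $T$ is \'etale over $K$, of degree $\deg\pi_{U'}$. Let $W=\langle w_1,\dots,w_n\rangle\subset U'$ be the hyperplane corresponding to $o'$. The base scheme of $W$ on $X_V$ is the disjoint union of $T$ and of a scheme supported at $\xi$.

Choose $h\in V$ that vanishes at none of these points, and such that
$$
d(h/w_1)\wedge d(w_2/w_1)\wedge\cdots\wedge d(w_n/w_1)\neq0.
$$
The last condition holds for $h\in U'\setminus W$, so we need to avoid only finitely many proper subspaces of $V$. Then $U:=W+Kh$ is good, and $o$ is the point corresponding to $W$. The fiber $\pi_U^{-1}(o)$ consists of $T$ and of the points over $\xi$. In particular, $\pi_U$ is \'etale along $T$, and
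$$
\deg\pi_U=\deg\pi_{U'}+e.
\eqno{(\ref{drop.lem}.3)}
$$

We compare $\Delta_U$ and $\Delta_{U'}$ on a curve that is common to the two projections. Let $\kappa$ be the function field of $\PP(W)$, and $C$ the regular, projective curve over $\kappa$ with function field $F$. Let $\ell\cong\PP^1_\kappa$ be the generic line through $o$, that is, the generic fiber of $B_o\PP(U)\to\PP(W)$. We denote its exceptional point again by $o$. Define $o'\in\ell'$ similarly. There are finite, separable morphisms
$$
\ell\stackrel{\rho}{\longleftarrow}C\stackrel{\rho'}{\longrightarrow}\ell'
$$
of degrees $\deg\pi_U$ and $\deg\pi_{U'}$. The closed points of $C$ are divisorial valuations of $F$. Let $S\subset C$ be the sum of those that are special and whose center is not in $T$. Set
$$
\Delta_\ell:=\disc(\rho)+\rho_*S\qtq{and}\Delta_{\ell'}:=\disc(\rho')+\rho'_*S.
$$
The discriminant of $\rho$ is a section of $(\det\rho_*\OO_C)^{-2}$, so Riemann--Roch on $\ell$ gives that
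$$
\deg\Delta_\ell=2\deg\rho-2\chi(\OO_C)+\deg S.
$$
The same holds for $\ell'$. Thus $\deg\Delta_\ell-\deg\Delta_{\ell'}=2e$ by (\ref{drop.lem}.3).

The local rings of $\ell\setminus\{o\}$ are local rings of $\PP(U)$. Hence $\Delta_\ell$ agrees with $\Delta_U$ on $\ell\setminus\{o\}$, and this part has degree $\deg\Delta_U-\mult_o\Delta_U$. The same applies to $\ell'$. Moreover, $o'\notin\Delta_{U'}$, and the points of $C$ over $o'$ are unramified and have their centers in $T$. So $\deg\Delta_{\ell'}=\deg\Delta_{U'}$. Writing $\delta$ for the coefficient of $o$ in $\Delta_\ell$, we get that
$$
\deg\Delta_U-\deg\Delta_{U'}=2e+\mult_o\Delta_U-\delta.
\eqno{(\ref{drop.lem}.4)}
$$

It remains to bound $\delta$. Since $\pi_U$ is \'etale along $T$, the points of $\rho^{-1}(o)$ with center in $T$ have total degree $\deg T$, and they contribute nothing to $\delta$. Let $e_y$ and $r_y$ be the ramification indices and residue degrees of the other points $y\in\rho^{-1}(o)$. Then $\sum e_yr_y=e$, and the coefficient of $o$ in $\rho_*S$ is at most $\sum r_y\leq e$.

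By (\ref{disc.lem}), the coefficient of $o$ in $\disc(\rho)$ is at most $\mult_o\Delta_U$. So $\delta\leq\mult_o\Delta_U+e$, and (\ref{drop.lem}.4) gives (\ref{drop.lem}.1).

If $e<p$, then every $y$ is tamely ramified, with separable residue extension. The coefficient of $o$ in $\disc(\rho)$ is then $\sum(e_y-1)r_y$. So $\delta\leq e$, and (\ref{drop.lem}.4) gives (\ref{drop.lem}.2). \qed

\begin{lem}\label{disc.lem}
Let $Z$ be a normal variety and $\pi:Z\to\A^n$ a finite, surjective, separable morphism. Let $A'\subset K(\A^n)$ be the valuation ring of $\mult_0$. Then the discriminant of the integral closure of $A'$ in $K(Z)$ has valuation at most $\mult_0\disc(\pi)$.
\end{lem}

Proof. Let $g$ be an equation of $\disc(\pi)$. It is enough to find a basis of $K(Z)$ over $K(\A^n)$ that is integral over $A'$, and whose discriminant is $g$ times a unit of $A'$. If $n\leq2$ then $\pi$ is flat, and a local basis of $\pi_*\OO_Z$ works.

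If $n\geq3$, choose linear coordinates such that $g$ is not identically 0 on the $x_1$-axis. Let $A$ be the localization of
$$
K(x_3/x_2,\dots,x_n/x_2)[x_1,x_2]
$$
at $(x_1,x_2)$. This is a 2-dimensional regular local ring contained in $A'$, so its integral closure $B$ in $K(Z)$ is free.

We compare the discriminant of $B$ with $g$ at the height 1 primes of $A$. The ring $A[1/x_2]$ is a localization of $K[x_1,\dots,x_n]$, so they agree away from $(x_2)$. The prime $(x_2)$ lies over the generic point of the $x_1$-axis. There $g$ is a unit and $\pi$ is \'etale by purity, so both are units at $(x_2)$. Thus a basis of $B$ works. \qed

\section{Germs of small multiplicity}\label{sec.2}

We show that the usual reduction of multiplicity works below $p$, provided that the coefficients can be made monomial.

\begin{say}[Toric charts]\label{toric.say}
Consider a morphism of $n$-dimensional tori given by $y_j=c_ju^{A_j}$, where $c_j\in K^\times$, and the integer matrix $A$ with rows $A_j$ has determinant prime to $p$. Let $\Sigma$ be a finite set of Laurent monomials in $u$.

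Cut the cone $\{v:\langle v,A_j\rangle\geq0\ \forall j\}$ by the hyperplanes on which two elements of $\Sigma$ agree, and take a regular subdivision \cite[Secs.2.4, 2.6]{Ful93}. We get a smooth toric variety $Y$ and a proper morphism $Y\to\A^n_y$. It is covered by charts $\A^n_z$, where $z_1,\dots,z_n$ is a basis of the group of Laurent monomials in $u$. On each chart $\Sigma$ is totally ordered by divisibility, and
$$
\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_n}{y_n}=\pm\det A\cdot\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_n}{z_n}.
$$

If $\Omega\subset K^n$ is compact and open, then so is its preimage in $Y(K)$. Cutting the preimage into compact, open subsets of the charts gives a Nash map $\tau:\Omega'\to\Omega$. The $u_i$ and the Jacobian $\jac\tau$ are monomial on $\Omega'$. If $y=u$, then $\tau$ is a parametrization of $\Omega$.
\end{say}

\begin{defn}\label{resolv.defn}
A Nash function $g$ is {\it resolvable} at $a\in K^n$ if some compact, open neighborhood of $a$ has a parametrization $\phi$ such that $(g\circ\phi)\cdot\jac\phi$ is monomial. Then $g\circ\phi$ and $\jac\phi$ are both monomial. The notion is unchanged by Nash coordinate changes, and by multiplying $g$ with a unit. We need two more properties.
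\begin{enumerate}
\item If $\phi$ parametrizes a neighborhood of $a$, and $(g\circ\phi)\cdot\jac\phi$ is resolvable at every point of $\phi^{-1}(a)$, then $g$ is resolvable at $a$.
\item If (\ref{param.thm}) holds in dimension $n$, then every nonzero $g\in R_a$ is resolvable.
\end{enumerate}

For (\ref{resolv.defn}.1), cover the compact set $\phi^{-1}(a)$ by finitely many neighborhoods that have the required parametrizations, and shrink them to be disjoint. Their union contains the preimage of a neighborhood of $a$. Now compose, and use the chain rule.

For (\ref{resolv.defn}.2), note that $g$ is a regular function on an irreducible, affine, \'etale neighborhood $X^\circ$ of $a$. A small neighborhood of $a$ is identified with a compact, open subset $\Omega\subset X^\circ(K)$. Apply (\ref{param.thm}) to a projective closure of $X^\circ$ and the form $g\,dx_1\wedge\cdots\wedge dx_n$, and restrict to $\Omega$.
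\end{defn}

\begin{prop}\label{mult.prop}
Assume that (\ref{param.thm}) holds in dimension $n-1$. Then every Nash germ in $n$ variables of multiplicity $<p$ is resolvable.
\end{prop}

Proof. We work at the origin, with coordinates $y=(y_1,\dots,y_{n-1})$ and $x$. After a linear coordinate change, the germ has the form
$$
g=b(y)\,g_1(y,x),\qtq{where} b\neq0\qtq{and}\mu:=\operatorname{ord}_xg_1(0,x)<p.
\eqno{(\ref{mult.prop}.1)}
$$
(At the start $b=1$.) We prove by induction on $\mu$ that all such germs are resolvable.

By Weierstrass preparation we may assume that $g_1=\sum_{j=0}^\mu a_j(y)x^{\mu-j}$, where $a_0=1$ and $a_j(0)=0$ for $j>0$. If $\mu>0$ then it is invertible in $K$. Replacing $x$ by $x+a_1/\mu$, we may assume that $a_1=0$.

By (\ref{resolv.defn}.2), the product of $b$ and of the nonzero $a_j$ is resolvable, say by $\psi$. Apply (\ref{resolv.defn}.1) to $\psi\times\operatorname{id}$, and absorb $\jac\psi$ into $b$. This reduces us to the case when $b$ and the nonzero $a_j$ are monomial at the origin. If $g_1=x^\mu$ then we are done; this covers $\mu\leq1$.

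Write the nonzero terms of $g_1$ as
$$
a_jx^{\mu-j}=\epsilon_j(y)\,m_j,
$$
where $\epsilon_j$ is a unit and $m_j$ is a monomial in $y,x$ of $x$-degree $\mu-j$. Let $\tau$ be the parametrization given by (\ref{toric.say}) for the identity matrix and $\Sigma=\{m_j\}$. By (\ref{resolv.defn}.1), it is enough to show that $(g\circ\tau)\cdot\jac\tau$ is resolvable at each $\eta\in\tau^{-1}(0)$.

Let $z_1,\dots,z_r$ be the coordinates of the chart that vanish at $\eta$, and $M$ the group generated by $z_{r+1},\dots,z_n$. Let $J$ be the set of those $j$ for which $m_j$ divides every element of $\Sigma$ in $R_\eta$. It is not empty; let $k$ be its largest element. Then $m_j/m_k\in M$ for $j\in J$. For $j\notin J$, the quotient $m_j/m_k$ is divisible by one of $z_1,\dots,z_r$, and so is each $y_i$. We have
$$
(g\circ\tau)\cdot\jac\tau=(\mbox{unit})\cdot(\mbox{monomial in }z_1,\dots,z_r)\cdot g_2,
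\qtq{where} g_2:=\sum_j\epsilon_j\frac{m_j}{m_k}.
$$

If every element of $M$ has $x$-degree 0, then $J=\{k\}$. So $g_2$ is a unit and we are done.

Otherwise we can change the basis of $M$ such that $z_{r+1},\dots,z_{n-1}$ have $x$-degree 0, and $w:=z_n$ has $x$-degree $c>0$. Set $w_0:=w(\eta)\neq0$, and use the coordinates
$$
y'_i:=z_i-z_i(\eta)\quad(i<n)\qtq{and}x':=w-w_0.
$$
On the line $y'=0$ the $y_i$ vanish, and so do the terms with $j\notin J$. The restriction of $g_2$ to this line is therefore
$$
Q(w)=\sum_{j\in J}\gamma_j\,w^{(k-j)/c},\qtq{where}\gamma_j\in K^\times.
$$
This is a nonzero polynomial of degree $\leq\mu$.

Suppose that $Q$ vanishes to order $\mu$ at $w_0$. Then $c=1$, $k=\mu$, and $Q=\gamma_0(w-w_0)^\mu$. The coefficient of $w^{\mu-1}$ is $-\mu\gamma_0w_0\neq0$. So $1\in J$, which is impossible since $a_1=0$.

Thus $(g\circ\tau)\cdot\jac\tau$ has the form (\ref{mult.prop}.1) in the coordinates $(y',x')$, with a smaller $\mu$. \qed

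\section{Charts on tame covers}\label{sec.3}

\begin{prop}\label{chart.prop}
Assume that (\ref{param.thm}) holds in dimension $n-1$. Let $U\subset V$ be good as in (\ref{good.say}), and $z\in Z_V(K)$ a point such that
$$
e_z(\pi_U)<p\qtq{and}\mult_{\pi_U(z)}\Delta_U<p.
$$
Then some compact, open neighborhood of $z$ in $Z_V(K)$ has a parametrization that makes the $f_j$ and $\omega$ monomial.
\end{prop}

Proof. Choose an affine chart $\A^n_x\subset\PP(U)$ with origin $\pi_U(z)$. Let $\pi:Z\to\A^n_x$ be the restriction of $\pi_U$, and $g$ an equation of $\Delta_U$. Write $\omega=f_0\,dx_1\wedge\cdots\wedge dx_n$. By (\ref{good.say}.1), $\pi$ is \'etale and $f_0,f_1,\dots,f_r$ are units over $(g\neq0)$.

There is an \'etale neighborhood $B$ of the origin such that $Z\times_{\A^n}B$ has an open and closed subscheme $Z_B\ni z$ of degree $e:=e_z(\pi)$ over $B$. Identify a small, compact, open neighborhood $\Omega$ of $0\in K^n$ with a subset of $B(K)$. Its preimage $N\subset Z_B(K)$ is then identified with a compact, open neighborhood of $z$ in $Z(K)$.

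By (\ref{mult.prop}), after shrinking $\Omega$, there is a parametrization $\phi:\Omega'\to\Omega$ such that $g\circ\phi$ and $\jac\phi$ are monomial. We describe $N\times_\Omega\Omega'$ over a small ball $\Omega_a$ around a point $a\in\Omega'$.

Translate the coordinates $y$ so that $a=0$. Set $R:=R_0$ and $S:=R[1/(y_1\cdots y_n)]$. Since $g\circ\phi$ is a unit in $S$, the pull-back of $Z_B$ is a finite, \'etale $S$-algebra of degree $e<p$. It is a product of normal domains $S_\alpha$, and these are described in (\ref{tame.lem}).

That description spreads out to an \'etale neighborhood of $a$. The factors containing a nontrivial extension of $K$ then contribute no $K$-points. So, over $\Omega_a\setminus(y_1\cdots y_n=0)$, the set $N\times_\Omega\Omega'$ is the disjoint union of sets
$$
\bigl\{u\in(K^\times)^n:(c_1u^{A_1},\dots,c_nu^{A_n})\in\Omega_a\bigr\},
\eqno{(\ref{chart.prop}.1)}
$$
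one for each of the remaining factors $S_\alpha$.

For such a factor let $\tau_\alpha:\Omega_\alpha\to\Omega_a$ be given by (\ref{toric.say}), and write $z_1,\dots,z_n$ for the coordinates of a chart. The set (\ref{chart.prop}.1) is the complement of the coordinate hyperplanes in $\Omega_\alpha$. At a point $\eta\in\tau_\alpha^{-1}(a)$, the homomorphism $R\to R_\eta$ extends to
$$
S_\alpha\to R_\eta[1/(z_1\cdots z_n)].
$$
Regular functions on $Z$ are integral over $K[x]$, and $R_\eta$ is normal, so their images lie in $R_\eta$. Thus the map from (\ref{chart.prop}.1) to $Z(K)$ extends to a Nash map near $\eta$. Its values lie in $N$, since $N$ is closed.

The functions $f_0,\dots,f_r$ and $\jac\phi$ are units in $S_\alpha$. So they are units in $R_\eta[1/(z_1\cdots z_n)]$, hence monomial at $\eta$. The pull-back of $\omega$ has coefficient $f_0\cdot\jac\phi\cdot\jac\tau_\alpha$, so it is also monomial at $\eta$. Since $\tau_\alpha$ is proper, after shrinking $\Omega_a$ all of this holds at every point of $\Omega_\alpha$.

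Finitely many of the balls $\Omega_a$ cover $\Omega'$. Two balls are either nested or disjoint, so we may assume that they are disjoint. The union of the maps $\Omega_\alpha\to N$ is the required parametrization. Indeed, (\ref{param.defn}.1) holds since $\tau_\alpha$, $\phi$ and $\pi$ are local isomorphisms almost everywhere. For almost every smooth point of $N$, its image in $\Omega$ has exactly one preimage in $\Omega'$, and that preimage avoids the coordinate hyperplanes of its ball. Then (\ref{chart.prop}.1) gives (\ref{param.defn}.2). \qed

\begin{lem}\label{tame.lem}
Let $R$ be the henselization of $K[y_1,\dots,y_n]$ at the origin, and $S:=R[1/(y_1\cdots y_n)]$. Let $S'$ be a domain that is finite and \'etale over $S$, of degree $<p$. Then one of the following holds.
\begin{enumerate}
\item $S'$ contains a nontrivial finite extension of $K$.
\item $S'\cong S\otimes_{K[y^{\pm1}]}K[u^{\pm1}]$, where $y_j=c_ju^{A_j}$, $c_j\in K^\times$, and $p\nmid\det A$.
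\end{enumerate}
\end{lem}

Proof. Let $K^s$ be a separable closure of $K$. If (\ref{tame.lem}.1) fails then, $S'$ being normal, $S'\otimes_KK^s$ is a domain. The degree of its Galois closure over $S\otimes_KK^s$ divides $(p-1)!$, so the cover is tame.

The ring $R\otimes_KK^s$ is regular and strictly henselian. Abhyankar's lemma \cite[XIII.5.3]{SGA1} says that every connected, tame cover of $S\otimes_KK^s$ is contained in the one obtained by adjoining the $y_j^{1/d}$, for some $d$ prime to $p$. So there is a lattice $\Z^n\subset M\subset\frac1d\Z^n$ such that
$$
S'\otimes_KK^s=\bigoplus_{m\in M/\Z^n}(S\otimes_KK^s)\,y^m.
$$
Since $(y^m)^d\in S$, each element of $\operatorname{Gal}(K^s/K)$ multiplies $y^m$ by a root of unity. The Galois group thus acts semilinearly on the line $K^sy^m$. By Hilbert's Theorem~90, this line contains a nonzero element of $S'$.

Doing this for a basis of $M$, we get units $u_1,\dots,u_n\in S'$. Then $y_j=c_ju^{A_j}$, where $|\det A|=[M:\Z^n]$ is prime to $p$. The constants $c_j$ are Galois invariant, so they lie in $K$. The map $S\otimes_{K[y^{\pm1}]}K[u^{\pm1}]\to S'$ is an isomorphism, since it becomes one over $K^s$. \qed

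\section{Assembling the charts}\label{sec.4}

\begin{say}[Proof of Theorem~\ref{param.thm}]
Let $n\geq1$. Since $p>(n+1)!$, the theorem holds in dimension $n-1$ by induction.

Write an embedding of $X$ into a projective space as $(h_0:\cdots:h_l)$, where $h_i\in K(X)^\times$. Add the $h_i$ to the list of the $f_j$, and let $Z:=Z_V$ be given by (\ref{small.prop}).

Since $p>(n+2)!$, we can apply (\ref{chart.prop}) at every point of $Z(K)$. Finitely many of the resulting neighborhoods $N_i$ cover $Z(K)$. Restrict the $i$th parametrization to the compact, open set $N_i\setminus\bigcup_{k<i}N_k$, and take the union. We get a parametrization $\psi:\Omega'\to Z(K)$ that makes the $f_j$, the $h_i$ and $\omega$ monomial.

Write $\Omega'$ as a finite, disjoint union of balls, on each of which these are units times Laurent monomials in the coordinates centered at one point. On each ball apply (\ref{toric.say}), with the identity matrix and the monomials of the $h_i$. The $f_j$ and $\omega$ stay monomial, and now on each chart one of the $h_i$ divides the others. So $(h_0:\cdots:h_l)$ defines a Nash map $\phi$ to $X(K)$.

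The varieties $X$ and $Z$ have isomorphic dense open subsets, whose complements are null. Hence $\phi$ is a parametrization of $X(K)$. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{main.thm} and Complement~\ref{main.compl}]\label{integral.say}
Apply (\ref{param.thm}) to a projective closure of $X$, and restrict the parametrization to $\Omega$. We get $\phi:\Omega'\to\Omega$, and may compute the integral on $\Omega'$.

Every point of $\Omega'$ is the center of a ball on which, after a translation,
$$
\phi^*f_j=\epsilon_j\prod_iy_i^{a_{ij}}\qtq{and}\phi^*\omega=\epsilon_0\prod_iy_i^{b_i-1}\,dy_1\wedge\cdots\wedge dy_n,
$$
where the $\epsilon_j$ are units, and all the $|\epsilon_j|$ and $\chi_j(\epsilon_j)$ are constant. Here $a_{ij}\geq0$ and $b_i\geq1$, since the $f_j$ and $\omega$ are regular on $X$. Finitely many disjoint such balls cover $\Omega'$.

The integral over a ball $(t^kO)^n$ is a constant, times a Laurent monomial in the $q^{-s_j}$, times
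$$
\prod_i\int_{t^kO}\theta_i(y)\,|y|^{\sigma_i-1}\,|dy|,
\qtq{where}\theta_i:=\prod_j\chi_j^{a_{ij}}\qtq{and}\sigma_i:=b_i+\sum_ja_{ij}s_j.
$$
The $i$th factor is 0 if $\theta_i$ is nontrivial, and otherwise it equals
$$
(1-q^{-1})\,\frac{q^{-k\sigma_i}}{1-q^{-\sigma_i}}.
$$
This proves (\ref{main.compl}). For $f\neq 0$, the case $X=\A^n$, $\Omega=O^n$, $r=1$, with the trivial character and the standard volume form, gives (\ref{main.thm}). The case $f=0$ is obvious. \qed
\end{say}

\end{document}
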